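# When do the corona and interpolation theorems hold for Dirichlet spaces of the polydisc?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the corona theorem for the multiplier algebra of the Dirichlet space of the polydisc $\mathbb D^n$, in every dimension. We also show that the interpolating sequences of this algebra are exactly the separated sequences that generate a Carleson measure, and that Pick's theorem holds up to a constant. On the disc and on the ball, such results belong to the theory of complete Pick spaces, which does not cover the polydisc when $n\ge2$.

The three results follow from one factorization: every vector-valued Dirichlet function is the product of a column multiplier and a zero-free scalar Dirichlet function, with control of the norms. To obtain it, we restrict functions to a random Cartesian grid, on which a one-dimensional estimate can be applied one axis at a time. This strategy has a parallel in work of Elvira, Gribonval, Soussen and Herzet on greedy sparse recovery.

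The results extend to the weighted spaces with kernel $\prod_i(1-z_i\bar\zeta_i)^{-a_i}$ when $\sum_i a_i<1$. The factorization, Pick and interpolation theorems fail when $\sum_i a_i>1$.

## 1. Introduction

Let $H$ be a Hilbert space of holomorphic functions with reproducing kernel $k$, and let $\mathcal M=\{\varphi:\varphi H\subseteq H\}$ be its multiplier algebra. Three questions about $\mathcal M$ go back to Pick and Carleson.

- *Corona problem.* If $f_1,\dots,f_r\in\mathcal M$ and $\sum_j|f_j|^2\ge\delta^2>0$, are there $g_j\in\mathcal M$ with $\sum_jf_jg_j=1$?
- *Interpolating sequences.* On which sequences can all bounded data be interpolated by multipliers?
- *Pick problem.* If $(1-\lambda(z)\overline{\lambda(\zeta)})k(z,\zeta)$ is positive semi-definite on a set $Z$, does $\lambda$ extend from $Z$ to a multiplier of controlled norm?

We study these questions for the spaces

$$
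\mathcal D_a=\Big\{u=\sum_{\alpha\in\mathbb N^n}u_\alpha z^\alpha:\ \sum_\alpha|u_\alpha|^2\prod_{i=1}^n(1+\alpha_i)^{1-a_i}<\infty\Big\},\qquad a\in[0,1)^n,
$$

on $\mathbb D^n$. The main case is $a=0$, the Dirichlet space of the polydisc.

For $n=1$ the answers are known, and they are tied to the *complete Pick property*. For a kernel normalized at the origin, this property means that $k(z,\zeta)=(1-\langle b(z),b(\zeta)\rangle)^{-1}$ for some map $b$ into the unit ball of a Hilbert space [AM]. The next example shows that this structure is lost as soon as $n=2$.

**Example 1 (No complete Pick kernel on the bidisc).** Give $\mathcal D_a$ any equivalent Hilbert norm for which the monomials are orthogonal and $\|1\|=1$. The quantity $|1-\langle x,y\rangle|^{1/2}$ satisfies the triangle inequality on a Hilbert ball [Ru, Prop. 5.1.2]. If $k$ were a complete Pick kernel, $|k|^{-1/2}$ would therefore satisfy it too. Take $x=(r,0)$, $y=(r,r)$ and $z=(0,r)$. As $r\to1$, both $k(x,y)$ and $k(y,z)$ tend to infinity, whereas $k(x,z)=1$. This is a contradiction. ∎

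We answer the three questions in every dimension under the assumption

$$
|a|:=a_1+\dots+a_n<1. \tag{1.1}
$$

The corona theorem holds, even for infinitely many generators (Theorem 3). Interpolating sequences are characterized by separation and the Carleson condition (Theorem 4). Pick's theorem holds up to a constant independent of $Z$ (Corollary 1). To our knowledge, all three problems were open for every $n\ge2$, including the case $a=0$. For the last two, the threshold $1$ in (1.1) cannot be raised (Example 2).

The method has a parallel in a different subject. In their analysis of Orthogonal Matching Pursuit, Elvira, Gribonval, Soussen and Herzet [EGSH] show that the Gram systems of completely monotone kernels on the line have nonnegative solutions. They deduce a maximum principle for linear combinations of kernels. This principle is false in several variables. For the product Laplace kernel, they recover it by enlarging the set of nodes to a Cartesian grid and treating each axis separately.

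Our argument has two similar steps for a Laplace kernel on a product of trees, with a grid chosen at random. On each realization of the grid, products of functions are easy to estimate because the variables separate. On average, the norms that occur are controlled by the Dirichlet norm. This is enough to divide a Dirichlet function by a suitable majorant and obtain a multiplier (Theorem 1).

Section 2 reviews earlier work. Section 3 describes the random grid and states the results, and Section 4 lists what remains open. The proofs are in Appendices A to D.

## Notations

We write $[n]=\{1,\dots,n\}$. For $S\subseteq[n]$, the complement is $S^c$, the corresponding block of variables is $z_S$, and $\partial_S=\prod_{i\in S}\partial/\partial z_i$. A subscript $S$ on a product object (a measure, a set, a space) denotes the product over $i\in S$.

The letters $\mathcal E,\mathcal F$ denote separable Hilbert spaces, with norm $|\cdot|$. If $\mathcal X$ is a Hilbert space of functions, then $\mathcal X(\mathcal E)=\mathcal X\otimes\mathcal E$. Lebesgue measure is $dV$. The letter $C$ denotes constants that depend only on $n$ and $a$, and $\approx$ means comparability up to such constants. Assumption (1.1) is in force everywhere except in the two examples.

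## 2. Related works and state of the art

### 2.1. Complete Pick setting

*Interpolation.* Carleson [C1] characterized the interpolating sequences of $H^\infty(\mathbb D)$. Bishop [Bi] and Marshall and Sundberg [MS] did the same for the multipliers of the Dirichlet space of the disc. Aleman, Hartz, McCarthy and Richter [AHMR2] extended the characterization to all complete Pick spaces, using the theorem of Marcus, Spielman and Srivastava [MSS]. Hartz [Ha] gave another proof through the column-row property.

*Corona theorems.* After Carleson's theorem [C2], the Dirichlet spaces of the disc were treated by Tolokonnikov [To], Xiao [Xi] and Trent [Tr]. Costea, Sawyer and Wick [CSW] proved the corona theorem for the Drury–Arveson and Dirichlet-type spaces of the ball. They first solve $\sum_j f_jg_j=u$ in the Hilbert space. They then pass to multipliers by the Toeplitz corona theorem [BTV], which requires the complete Pick property.

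*Factorization.* In a complete Pick space every function is a quotient of multipliers [AHMR1]. Jury and Martin [JM] proved that a vector-valued function is the product of a column multiplier and a scalar function. Theorem 1 is the analogue of their result on the polydisc.

### 2.2. Polydisc setting

*Hardy space.* Berndtsson, Chang and Lin [BCL] showed that separation and the Carleson condition do not imply interpolation for $H^\infty(\mathbb D^2)$. The Hilbert space version of the corona problem is solved for $H^2(\mathbb D^n)$ [Li]. The known passage to bounded solutions, due to Amar [Am] and to Trent and Wick [TW], needs uniform estimates in a whole family of weighted spaces.

*Dirichlet spaces.* Here the work has concentrated on Carleson measures. Arcozzi, Mozolyako, Perfekt and Sarfatti [AMPS] characterized Carleson measures and multipliers on the bidisc, and identified the failure of the maximum principle as the main obstacle. A one-box criterion is proved for $n\le3$ in [MPVZ] and the papers cited there. Paparizos and Psaromiligkos [PP] recently obtained it for all $n$. These results make condition (C) of Theorem 4 explicit. They do not construct multipliers with prescribed values, and our proofs do not use them.

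*Borrowed tools.* We use the following ideas.

- The relation between percolation and capacity on a tree is due to Lyons [Ly]. Our proof of it follows Benjamini, Pemantle and Peres [BPP]. Products of independent random sets are classical in multiparameter potential theory [FS].
- The sector property (3.1) of the kernel is used in [AMPS, MPVZ].
- The iteration in the proof of Theorem 1 is that of Rubio de Francia [RF].
- The minimax step in the proof of Theorem 2 is of the kind found in [Am, TW].
- The Koszul complex is used as in Hörmander [Hö], and formula (C.2) is a variant of one in [CHZ].
- The proof of Theorem 4 adapts the row and column arguments of [AHMR2].

## 3. Main results

### 3.1. Main ingredients

*Spaces and multipliers.* Let $m_i$ be the probability measure on $\mathbb D$ proportional to $(1-|z|^2)^{a_i}dV$, and let $m=m_1\otimes\dots\otimes m_n$. From now on $H$ is $\mathcal D_a$ with the equivalent norm

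$$
\|u\|^2=\sum_{S\subseteq[n]}\int_{\mathbb D^n}|\partial_Su|^2\,dm .
$$

Thus $H=H_1\otimes\dots\otimes H_n$, where $H_i$ is the corresponding space on the disc. Its kernel is $k(z,\zeta)=k_\zeta(z)$. A function $\Phi\in H(\mathcal E)$ is a *column multiplier* if

$$
\|\Phi\|_{\mathcal M}:=\sup\{\|u\Phi\|:\ u\in H,\ \|u\|\le1\}<\infty .
$$

These functions form the space $\mathcal M(\mathcal E)$, and $\mathcal M=\mathcal M(\mathbb C)$.

*A kernel with values in a sector.* Fix $c_0\ge1$ with $|a|+n/c_0<1$. Let $\kappa(z,\zeta)=\prod_i\kappa_i(z_i,\zeta_i)$, where

$$
\kappa_i(z,\zeta)=(1-z\bar\zeta)^{-a_i}\ \text{ if }a_i>0,\qquad
\kappa_i(z,\zeta)=c_0+\log\frac2{1-z\bar\zeta}\ \text{ if }a_i=0 .
$$

Comparing Taylor coefficients shows that $\kappa$ is the reproducing kernel of $H$ for an equivalent norm $\|\cdot\|_\kappa$. We have $|\arg\kappa_i|\le\pi a_i/2$ in the first case and $|\arg\kappa_i|\le\pi/(2c_0)$ in the second. Hence

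$$
|\kappa(z,\zeta)|\le C\operatorname{Re}\kappa(z,\zeta). \tag{3.1}
$$

This is the only use of (1.1).

*Random Cartesian grids.* Let $T$ be the tree of half-open dyadic subintervals of $[0,1)$. An interval $I$ has length $2^{-\ell(I)}$ and, unless it is the root, a parent $\hat I$. The cells

$$
R_I=\{re^{2\pi it}:\ t\in I,\ 1-2^{-\ell(I)}\le r<1-2^{-\ell(I)-1}\}
$$

form a partition of $\mathbb D$. For $Q=(I_1,\dots,I_n)\in T^n$, put $R_Q=\prod_iR_{I_i}$. Define

$$
w_i(I)=2^{a_i\ell(I)},\qquad K_i(I,J)=\sum_{P\in T,\ P\supseteq I\cup J}w_i(P).
$$

In the $i$th copy of $T$, keep the edge between $\hat I$ and $I$ with probability $K_i(\hat I,\hat I)/K_i(I,I)$. All these choices are independent. Let $\Gamma_i$ be the set of vertices that remain connected to the root, so that $\mathbb P(I\in\Gamma_i)=1/K_i(I,I)$.

**Definition 1 (Random grid).** Put $G_i=\bigcup_{I\in\Gamma_i}R_I$. The *random grid* is $G=G_1\times\dots\times G_n$, and its set of cells is $\Gamma=\Gamma_1\times\dots\times\Gamma_n$. We set

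$$
\xi_i(z_i)=\frac{\mathbf 1_{\{z_i\in G_i\}}}{\mathbb P(z_i\in G_i)},\qquad
\xi(z)=\prod_i\xi_i(z_i),\qquad
\mathbb E_zX=\mathbb E[\xi(z)X].
$$

Thus $\mathbb E_z$ is the conditional expectation given $z\in G$. If $P$ is the smallest common ancestor of $I$ and $J$, then $\mathbb P(I,J\in\Gamma_i)=\mathbb P(I\in\Gamma_i)\mathbb P(J\in\Gamma_i)/\mathbb P(P\in\Gamma_i)$. It follows that

$$
\mathbb E[\xi_i(z)\xi_i(\zeta)]=K_i(I,J),\qquad z\in R_I,\ \zeta\in R_J. \tag{3.2}
$$

After normalization, the kernel $\prod_iK_i$ equals $\exp(-\sum_i\operatorname{dist}_i)$, where the edge between $\hat I$ and $I$ has length $\frac12\log\big(K_i(I,I)/K_i(\hat I,\hat I)\big)$. So the normalized variables $\xi(z)$ form a Laplace dictionary as in [EGSH], with lines replaced by trees.

**Definition 2 (Grid norm).** For $u\in H(\mathcal E)$, the *grid norm* of $u$ is the random variable

$$
N(u)=\sum_{S\subseteq[n]}\Big(\int_{\mathbb D^S}\ \sup_{z_{S^c}\in G_{S^c}}|\partial_Su(z_S,z_{S^c})|^2\ \xi_S(z_S)\,dm_S(z_S)\Big)^{1/2}.
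$$

The term $S=\emptyset$ is $\sup_G|u|$, and $N(1)=1$. The next two propositions contain what Theorem 1 needs from this construction. They are proved in Appendix A.

**Proposition 1.**

*i) For every $u\in H(\mathcal E)$, we have $\mathbb E\,N(u)^2\le C\|u\|^2$.*

*ii) Let $S_0,\dots,S_r\subseteq[n]$ be pairwise disjoint, possibly empty, and let $u_j\in H(\mathcal E_j)$. For every realization of the grid,*

$$
\int_{\mathbb D^n}\prod_{j=0}^r|\partial_{S_j}u_j|^2\,\xi\,dm\le C\prod_{j=0}^rN(u_j)^2 .
$$

**Proposition 2 (Holomorphic majorants).** *For every square integrable random variable $X\ge0$, there is $F\in H$ such that $\|F\|\le C(\mathbb EX^2)^{1/2}$ and $\operatorname{Re}F(z)\ge\mathbb E_zX$ for all $z\in\mathbb D^n$.*

### 3.2. Factorization and Pick interpolation

**Theorem 1 (Factorization).** *For every $h\in H(\mathcal E)$ with $\|h\|\le1$, there is $U\in H$ such that*

$$
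\operatorname{Re}U\ge1,\qquad\|U\|\le C,\qquad\|h/U\|_{\mathcal M}\le C,\qquad\|1/U\|_{\mathcal M}\le C .
$$

The constant does not depend on $\mathcal E$. Because of this, Hilbert space solutions of pointwise linear equations can be turned into multiplier solutions. The next statement replaces the Toeplitz corona theorem.

**Theorem 2 (Lifting).** *Let $Z\subseteq\mathbb D^n$. For $z\in Z$, let $\Theta_z:\mathcal E\to\mathcal F$ be a bounded operator and let $b_z\in\mathcal F$. Assume that for every $u\in H$ there is $g\in H(\mathcal E)$ with*

$$
\|g\|\le M\|u\|,\qquad\Theta_zg(z)=u(z)b_z\quad(z\in Z).
$$

*Then there is $\Phi\in\mathcal M(\mathcal E)$ with $\|\Phi\|_{\mathcal M}\le CM$ and $\Theta_z\Phi(z)=b_z$ for all $z\in Z$.*

Both theorems are proved in Appendix B.

**Corollary 1 (Pick's theorem up to a constant).** *Let $Z\subseteq\mathbb D^n$ and $\lambda:Z\to\mathbb C$. If $(1-\lambda(z)\overline{\lambda(\zeta)})k(z,\zeta)$ is positive semi-definite on $Z$, then $\lambda$ extends to a multiplier of norm at most $C$.*

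*Proof.* The hypothesis says that $Ak_z=\overline{\lambda(z)}k_z$ defines a contraction on the closed span of $\{k_z:z\in Z\}$. Extend $A$ by zero on the orthogonal complement. Then $g=A^*u$ satisfies $\|g\|\le\|u\|$ and $g=\lambda u$ on $Z$. Apply Theorem 2. ∎

The same proof works for the kernel of any equivalent Hilbert norm, with a constant depending on that norm. Theorem 1 also has the following consequences, proved in Appendix D.

**Corollary 2.**

*i) Every function in $H$ is a quotient of two multipliers with a zero-free denominator. In particular, $H$ and $\mathcal M$ have the same zero sets.*

*ii) Every closed $\mathcal M$-invariant subspace of $H$ is generated by the multipliers it contains.*

*iii) If $\sum_j\|u_j\|\|v_j\|\le1$, then $\sum_ju_jv_j=uv$ for some $u,v\in H$ with $\|u\|\|v\|\le C$.*

### 3.3. The corona theorem

**Theorem 3.** *Let $f=(f_j)\in\mathcal M(\ell^2)$ satisfy $\|f\|_{\mathcal M}\le1$ and $\sum_j|f_j|^2\ge\delta^2>0$ on $\mathbb D^n$. Then there is $g=(g_j)\in\mathcal M(\ell^2)$ with*

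$$
\sum_jf_jg_j=1,\qquad\|g\|_{\mathcal M}\le C\,\delta^{-(n+1)2^{n+1}} .
$$

*In particular, $\mathbb D^n$ is dense in the maximal ideal space of $\mathcal M$.*

The last assertion is the usual reformulation of the case of finitely many $f_j$. The theorem is proved in Appendix C.

### 3.4. Interpolating sequences

**Theorem 4.** *For a sequence $(z_j)$ of distinct points of $\mathbb D^n$, the following are equivalent.*

*i) The map $\varphi\mapsto(\varphi(z_j))$ sends $\mathcal M$ onto $\ell^\infty$.*

*ii) The map $u\mapsto(u(z_j)/\|k_{z_j}\|)$ sends $H$ boundedly onto $\ell^2$.*

*iii) The separation and Carleson conditions hold:*

$$
\text{(S)}\quad\sup_{j\ne l}\frac{|k(z_j,z_l)|}{\|k_{z_j}\|\,\|k_{z_l}\|}<1,
\qquad
\text{(C)}\quad\sup_{\|u\|\le1}\sum_j\frac{|u(z_j)|^2}{\|k_{z_j}\|^2}<\infty .
$$

*In that case there is a bounded linear interpolation operator $\ell^\infty\to\mathcal M$.*

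The proof is in Appendix D. For $a=0$, condition (C) is equivalent to the one-box test of [PP], so the characterization is geometric. We now show that a restriction such as (1.1) is necessary.

**Example 2 (Failure for $|a|>1$).** Let $a\in[0,1)^n$ with $|a|>1$, and define $\kappa$ with $c_0=1$. For $\zeta\in\mathbb D$, let $p(\zeta)$ have $i$th coordinate $\zeta$ if $a_i>0$, and $0$ otherwise. Then $\kappa(p(\zeta),p(\eta))$ is a constant multiple of $(1-\zeta\bar\eta)^{-|a|}$, the kernel of a weighted Bergman space.

By Seip's density theorem [Se], a sequence $(\zeta_j)$ whose mutual hyperbolic distances exceed a large enough constant is interpolating for that space. A maximal such sequence satisfies $\sum_j(1-|\zeta_j|)=\infty$. The points $p(\zeta_j)$ have the same normalized Gram matrix as the $\zeta_j$, so they satisfy ii) of Theorem 4.

If a multiplier $\varphi$ vanishes at all of these points but one, then $\varphi\circ p$ is bounded and its zeros violate the Blaschke condition. Hence $\varphi\circ p=0$. So Theorem 4 and Corollary 1 fail. Theorems 1 and 2 fail as well, since Corollary 1 is deduced from them without further use of (1.1). ∎

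## 4. Conclusion - discussion

The Dirichlet space of the polydisc lacks the complete Pick structure, but it has the main scalar consequences of that structure up to constants. They follow from two facts: the Dirichlet norm controls the average of a norm that behaves well under products, and the kernel takes its values in a sector. Several questions are left open.

*Larger exponents.* We do not settle the case $|a|=1$. Example 2 does not concern the corona problem, and we make no claim about that problem when $|a|\ge1$ or for $H^\infty(\mathbb D^n)$.

*Matrix-valued data.* Theorem 2 produces columns. We do not know whether Corollary 1 holds for matrices with a constant independent of their size.

*Constants.* The exponent of $\delta$ in Theorem 3 comes from a crude induction and is unlikely to be optimal.

## Appendix A. Proofs related to the random grid

For $f:T^n\to[0,\infty)$ and $w=w_1\otimes\dots\otimes w_n$, put

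$$
\mathcal If(Q)=\sum_{P\supseteq Q}f(P),\qquad\|f\|_w^2=\sum_P\frac{f(P)^2}{w(P)},
$$

where inclusion is understood in each coordinate.

### A.1. From one axis to the grid

**Lemma 1.** *We have $\mathbb E\sup_{Q\in\Gamma}\mathcal If(Q)^2\le32^n\|f\|_w^2$.*

*Proof.* We may assume that $\|f\|_w<\infty$. We begin with $n=1$ and drop the index $i$.

*Step 1: a nonnegative solution of a triangular Gram system.* Let $I_1,\dots,I_r$ be disjoint dyadic intervals, numbered from left to right. Let $E_j$ be the event that $I_j$ is the first of them to belong to $\Gamma$, and let $\nu_j=\mathbb P(E_j)$.

The event $E_j$ depends only on the edges of the paths from the root to $I_1,\dots,I_j$. For $l\ge j$, the path to $I_l$ leaves the union of these paths at the smallest common ancestor of $I_j$ and $I_l$. On $E_j$, this ancestor lies in $\Gamma$. By independence,

$$
\mathbb P(E_j\cap\{I_l\in\Gamma\})=\nu_j\,\frac{K(I_j,I_l)}{K(I_l,I_l)} .
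$$

Summing over $j\le l$ gives $\sum_{j\le l}K(I_j,I_l)\nu_j=1$. By symmetry of $K$,

$$
\sum_{j,l}K(I_j,I_l)\nu_j\nu_l\le2\sum_l\nu_l . \tag{A.1}
$$

*Step 2: a weak type bound.* Let $g\ge0$, and suppose that $\mathcal Ig(I_j)\ge1$ for all $j$. By the Cauchy–Schwarz inequality and the definition of $K$,

$$
\sum_j\nu_j\le\sum_Pg(P)\sum_{j:\,I_j\subseteq P}\nu_j\le\|g\|_w\Big(\sum_{j,l}K(I_j,I_l)\nu_j\nu_l\Big)^{1/2}.
$$

With (A.1), this yields $\sum_j\nu_j\le2\|g\|_w^2$. Apply this to finite families of maximal intervals of $\{\mathcal Ig\ge1\}$, and let the families increase. Since $\Gamma$ contains the ancestors of its elements, we obtain

$$
\mathbb P\big(\exists I\in\Gamma:\ \mathcal Ig(I)\ge1\big)\le2\|g\|_w^2 . \tag{A.2}
$$

*Step 3: truncation.* We use Maz'ya's truncation argument. For $l\in\mathbb Z$, let $\tau_l(t)=\min\{(t-2^{l-1})_+,2^{l-1}\}$. These functions are nondecreasing, and $\sum_l\tau_l(t)=t$ for $t\ge0$. Hence $\tau_l(\mathcal If)=\mathcal If_l$ with $f_l\ge0$ and $\sum_lf_l=f$. In particular, $\sum_l\|f_l\|_w^2\le\|f\|_w^2$. Applying (A.2) to $2^{1-l}f_l$, we find

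$$
\mathbb E\sup_\Gamma(\mathcal If)^2\le\sum_l4^{l+1}\,\mathbb P\Big(\sup_\Gamma\mathcal If>2^l\Big)\le32\sum_l\|f_l\|_w^2\le32\|f\|_w^2 .
$$

*Step 4: one axis at a time.* For $n\ge2$, write $\Gamma=\Gamma_1\times\Gamma'$, and let $\mathcal I'$ act in the last $n-1$ variables. Put $g(J)=\sup_{Q'\in\Gamma'}\mathcal I'[f(J,\cdot)](Q')$. Because $\Gamma$ is a Cartesian product,

$$
\sup_\Gamma\mathcal If\le\sup_{I\in\Gamma_1}\sum_{J\supseteq I}g(J).
$$

The function $g$ is independent of $\Gamma_1$. The case $n=1$ gives

$$
\mathbb E\sup_\Gamma(\mathcal If)^2\le32\sum_J\frac{\mathbb E\,g(J)^2}{w_1(J)},
$$

and induction on $n$ completes the proof. ∎

### A.2. From trees to the polydisc

Let $L_i=L^2(m_i)$. Let $W_i$ be the Sobolev space on $\mathbb D$ with squared norm

$$
\int\big(|u|^2+|\partial u|^2+|\bar\partial u|^2\big)\,dm_i .
$$

Then $H_i$ is the kernel of $\bar\partial:W_i\to L_i$, with the induced norm.

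An *operator of type $B$* is a product $D=\prod_{i\in B}D_i$ with $D_i\in\{\partial_i,\bar\partial_i\}$. The squared norm of the Hilbert tensor product $W=W_1\otimes\dots\otimes W_n$ is the sum of $\int|Du|^2dm$ over all operators of all types.

For $I\in T$, let $\Delta_I$ be a hyperbolic disc centred at a point of $R_I$. Its radius is an absolute constant, so large that $\Delta_I$ contains the hyperbolic $1$-neighbourhood of $R_I\cup R_{\hat I}$ (of $R_I$ alone for the root). Then $\Delta_I$ is a Euclidean disc of radius $\approx2^{-\ell(I)}$, on which $1-|z|\approx2^{-\ell(I)}$. These discs have bounded overlap. Put $\Delta_Q=\prod_i\Delta_{I_i}$ and

$$
\mathcal A_Q(u)=\Big(\frac1{V(\Delta_Q)}\int_{\Delta_Q}|u|^2dV\Big)^{1/2},\qquad u^*=\sup_{Q\in\Gamma}\mathcal A_Q(u).
$$

For holomorphic $u$, the sub-mean value inequality gives

$$
\sup_{R_Q}|u|\le C\mathcal A_Q(u). \tag{A.3}
$$

**Lemma 2.** *For $u\in W(\mathcal E)$, we have $\mathbb E(u^*)^2\le C\|u\|_W^2$.*

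*Proof.* In one variable, Poincaré's inequality on a disc $\Delta$ reads

$$
\frac1{V(\Delta)}\int_\Delta|u-u_\Delta|^2dV\le C\int_\Delta|\nabla u|^2dV,
$$

where $u_\Delta$ is the mean of $u$. Both $\Delta_J$ and $\Delta_{\hat J}$ contain $R_{\hat J}$, and the three sets have comparable areas. Comparing with the mean over $R_{\hat J}$, we get

$$
|u_{\Delta_J}-u_{\Delta_{\hat J}}|\le C\big(\|\nabla u\|_{L^2(\Delta_J)}+\|\nabla u\|_{L^2(\Delta_{\hat J})}\big).
$$

Summing along the path from $I$ to the root yields

$$
\mathcal A_I(u)\le C\sum_{J\supseteq I}\Big(\int_{\Delta_J}\big(|u|^2+|\partial u|^2+|\bar\partial u|^2\big)\,dV\Big)^{1/2}.
$$

This holds for functions with values in any Hilbert space. We may therefore apply it in each variable in turn, regarding the other variables as part of the target space. The result is

$$
\mathcal A_Q(u)\le C\,\mathcal If(Q),\qquad f(P)^2=\sum_D\int_{\Delta_P}|Du|^2dV .
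$$

On $\Delta_P$ we have $dm\approx dV/w(P)$. Bounded overlap then gives $\|f\|_w\le C\|u\|_W$, and Lemma 1 concludes the proof. ∎

Assumption (1.1) passes to subsets of the coordinates, so all our statements also hold in any block of variables.

### A.3. Proof of Proposition 1

*Item i).* Fix $S$. The variable $\xi_S(z_S)$ has mean $1$ and is independent of $G_{S^c}$. Use (A.3) and Lemma 2 in the variables $z_{S^c}$. The expected square of the term of $N(u)$ indexed by $S$ is then

$$
\int_{\mathbb D^S}\mathbb E\sup_{G_{S^c}}|\partial_Su(z_S,\cdot)|^2\,dm_S
\le C\int_{\mathbb D^S}\|\partial_Su(z_S,\cdot)\|_{H_{S^c}}^2\,dm_S\le C\|u\|^2 .
$$

*Item ii).* The integrand vanishes outside $G$. For $z\in G$,

$$
|\partial_{S_j}u_j(z)|\le\sup_{y\in G_{S_j^c}}|\partial_{S_j}u_j(z_{S_j},y)| ,
$$

and the right-hand side depends only on $z_{S_j}$. The sets $S_j$ are disjoint and $\xi\,dm$ is a product measure, so the resulting integral factorizes. The factor associated with $u_j$ is at most $N(u_j)^2$. Each coordinate $i\notin\bigcup_jS_j$ contributes

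$$
\int\xi_i\,dm_i\le\sum_IK_i(I,I)\,m_i(R_I)\le C\sum_{\ell\ge0}2^\ell\,(\ell+1)2^{a_i\ell}\,2^{-(2+a_i)\ell}\le C .\qquad∎
$$

### A.4. Proof of Proposition 2

Let $z\in R_I$ and $\zeta\in R_J$, and suppose that the smallest common ancestor of $I$ and $J$ has length $2^{-\ell}$. Then $|1-z\bar\zeta|\le C2^{-\ell}$. Also, $K_i(I,J)\le C2^{a_i\ell}$ if $a_i>0$, and $K_i(I,J)=\ell+1$ if $a_i=0$. In both cases $K_i(I,J)\le C|\kappa_i(z,\zeta)|$. By (3.1) and (3.2),

$$
1\le\mathbb E[\xi(z)\xi(\zeta)]\le C\operatorname{Re}\kappa(z,\zeta),\qquad z,\zeta\in\mathbb D^n. \tag{A.4}
$$

Put $\psi(z)=\mathbb E_zX$, and fix points $z^1,\dots,z^r\in\mathbb D^n$. For $t\in[0,\infty)^r$, let $F_t=\sum_jt_j\kappa(\cdot,z^j)$. Then $\|F_t\|_\kappa^2=\sum_{j,l}t_jt_l\operatorname{Re}\kappa(z^j,z^l)$. By (A.4), we have $\sum_jt_j\le C\|F_t\|_\kappa$ and

$$
\sum_jt_j\psi(z^j)=\mathbb E\Big[X\sum_jt_j\xi(z^j)\Big]\le C(\mathbb EX^2)^{1/2}\|F_t\|_\kappa . \tag{A.5}
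$$

Hence $2\sum_jt_j\psi(z^j)-\|F_t\|_\kappa^2$ attains its maximum on $[0,\infty)^r$. At a maximizer, the first-order conditions give $\operatorname{Re}F_t(z^j)\ge\psi(z^j)$ for all $j$, with equality when $t_j>0$. Therefore

$$
\|F_t\|_\kappa^2=\sum_jt_j\operatorname{Re}F_t(z^j)=\sum_jt_j\psi(z^j).
$$

By (A.5), $\|F_t\|\le C(\mathbb EX^2)^{1/2}$, with $C$ independent of the points.

The sets

$$
\{F\in H:\ \|F\|\le C(\mathbb EX^2)^{1/2},\ \operatorname{Re}F(z)\ge\psi(z)\},\qquad z\in\mathbb D^n,
$$

are weakly compact. We have shown that any finitely many of them intersect, so they have a common element. ∎

## Appendix B. Proofs of Theorems 1 and 2

### B.1. Proof of Theorem 1

*Construction of $U$.* Let $F_0$ be the majorant that Proposition 2 gives for $1+N(h)$. Given $F_j$, let $F_{j+1}$ be the majorant for $N(F_j)$. All these functions have nonnegative real part. By Proposition 1 i), we have $\|F_0\|\le C$ and $\|F_{j+1}\|\le\gamma\|F_j\|$, where $\gamma\ge1$ depends only on $n$ and $a$. Define

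$$
U=\sum_{j\ge0}(2\gamma)^{-j}F_j .
$$

Then $\|U\|\le2\|F_0\|\le C$ and $\operatorname{Re}U(z)\ge\mathbb E_z[1+N(h)]\ge1$.

The series and its derivatives converge pointwise, so Minkowski's inequality gives $N(U)\le\sum_j(2\gamma)^{-j}N(F_j)$. Consequently,

$$
\mathbb E_zN(U)\le\sum_{j\ge0}(2\gamma)^{-j}\operatorname{Re}F_{j+1}(z)\le2\gamma\operatorname{Re}U(z).
$$

The variable $X=1+N(h)+N(U)$ is almost surely finite, and $\mathbb E_zX\le C|U(z)|$. Since $\mathbb E_z$ is the expectation for a probability measure, Jensen's inequality yields

$$
|U(z)|^{-2r}\le C(\mathbb E_zX)^{-2r}\le C\,\mathbb E\big[\xi(z)X^{-2r}\big],\qquad1\le r\le n+1. \tag{B.1}
$$

*Multiplier estimate.* Let $v$ be either $h$ or the constant $1$, so that $N(v)\le X$. Let $u\in H$ and $S\subseteq[n]$. By the product and chain rules, $\partial_S(uv/U)$ is a linear combination of at most $C$ terms

$$
Y=U^{-r}\,\partial_{S_0}u\ \partial_{S_1}v\ \prod_{j=2}^r\partial_{S_j}U,\qquad1\le r\le n+1,
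$$

where $S_0,\dots,S_r$ are pairwise disjoint and the coefficients are bounded by $C$. Apply (B.1), Tonelli's theorem and Proposition 1 ii):

$$
\begin{aligned}
\int|Y|^2dm
&\le C\,\mathbb E\Big[X^{-2r}\int|\partial_{S_0}u|^2|\partial_{S_1}v|^2\prod_{j=2}^r|\partial_{S_j}U|^2\,\xi\,dm\Big]\\
&\le C\,\mathbb E\big[X^{-2r}N(u)^2N(v)^2N(U)^{2r-2}\big]\\
&\le C\,\mathbb E\,N(u)^2 .
\end{aligned}
$$

By Proposition 1 i), this is at most $C\|u\|^2$. Hence $\|uv/U\|\le C\|u\|$. ∎

### B.2. Proof of Theorem 2

By scaling, we may take $M=1$. Let $C_1$ be the constant of Theorem 1. Let $\mathcal S$ be the convex set of holomorphic maps $\Phi:\mathbb D^n\to\mathcal E$ such that $\Theta_z\Phi(z)=b_z$ on $Z$. Fix a dense sequence $(u_j)$ in the unit sphere of $H$, with $u_1=1$.

*Step 1: one average at a time.* Let $t$ be a probability vector in $\mathbb R^r$, and put $t_j'=(t_j+1/r)/2$. The function $h=(\sqrt{t_j'}\,u_j)_{j\le r}$ has norm $1$ in $H(\mathbb C^r)$. Let $U$ be given by Theorem 1, and let $g$ be given by the hypothesis for $u=U$. Then $\Phi=g/U$ belongs to $\mathcal S$. Applying the column multiplier $h/U$ to each component of $g$, we get

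$$
\sum_jt_j'\|u_j\Phi\|^2=\|g\otimes(h/U)\|^2\le C_1^2\|g\|^2\le C_1^4 .
$$

So all the norms $\|u_j\Phi\|$, $j\le r$, are finite, and $\sum_jt_j\|u_j\Phi\|^2\le2C_1^4$.

*Step 2: minimax.* Consider the nonempty convex set

$$
\mathcal V=\{s\in\mathbb R^r:\ \text{there is }\Phi\in\mathcal S\text{ with }\|u_j\Phi\|^2\le s_j\text{ for all }j\le r\}.
$$

Suppose that it does not meet the open convex set $\{s:\max_js_j<3C_1^4\}$. The latter set is unbounded below in every coordinate, so a separating functional can be normalized to a probability vector $t$. It satisfies $\sum_jt_js_j\ge3C_1^4$ on $\mathcal V$, which contradicts Step 1. Hence there is $\Phi_r\in\mathcal S$ with $\|u_j\Phi_r\|^2\le3C_1^4$ for all $j\le r$.

*Step 3: passage to the limit.* Since $u_1=1$, a subsequence of $(\Phi_r)$ converges weakly in $H(\mathcal E)$ to some $\Phi$. The point values converge weakly in $\mathcal E$, so $\Phi\in\mathcal S$.

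By weak compactness, a closed ball of $H(\mathcal E)$ contains all pointwise weak limits of its elements. Thus $\|u_j\Phi\|^2\le3C_1^4$ for every $j$. By density and the same remark, this bound holds for every unit vector of $H$. ∎

## Appendix C. Proof of Theorem 3

A *mixed space* is a Hilbert tensor product $\mathcal X=\mathcal X_1\otimes\dots\otimes\mathcal X_n$ with $\mathcal X_i\in\{H_i,W_i,L_i\}$. Its squared norm is the sum of $\int|Du|^2dm$ over the operators $D$ whose type avoids $\{i:\mathcal X_i=L_i\}$.

### C.1. Multipliers act on mixed spaces

**Lemma 3.** *Let $\Phi\in\mathcal M(\mathcal E)$ with $\|\Phi\|_{\mathcal M}\le1$. Then $|\Phi|\le1$. Moreover, for $B\subseteq[n]$, $y\in\mathbb D^{B^c}$ and $v\in W_B(\mathcal F)$,*

$$
\int_{\mathbb D^B}|\partial_B\Phi(z_B,y)|^2\,|v(z_B)|^2\,dm_B\le C\|v\|_{W_B}^2 . \tag{C.1}
$$

*Proof.* Let $k'_y$ be the kernel of $H_{B^c}$ at $y$, and let $v\in H_B$. Multiply $v\otimes k'_y$ by $\Phi$ and evaluate at $z_{B^c}=y$. This evaluation has norm $\|k'_y\|$, so we obtain

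$$
\|v\,\Phi(\cdot,y)\|_{H_B}\le\|v\|_{H_B}.
$$

The case $B=\emptyset$ gives $|\Phi|\le1$.

*Holomorphic $v$.* We prove (C.1) for $v\in H_B$ by induction on the size of $B$, using

$$
v\,\partial_B\Phi=\partial_B(v\Phi)-\sum_{S\subsetneq B}\partial_{B\setminus S}v\ \partial_S\Phi .
$$

The first term on the right has just been estimated. For the term indexed by $S$, apply the induction hypothesis to $\partial_{B\setminus S}v$ as a function of $z_S$, and then integrate in $z_{B\setminus S}$.

*General $v$.* We work in the variables $z_B$, with $y$ fixed. By Lemma 2 and Proposition 2, there is $F\in H_B$ with $\|F\|\le C\|v\|_{W_B}$ and $\operatorname{Re}F(z)\ge\mathbb E_zv^*$. If $z\in R_Q$, then $\mathbb E_z$ conditions on the event $Q\in\Gamma$. Therefore $|F|\ge\mathcal A_Q(v)$ on $R_Q$. Applying (A.3) to $F\partial_B\Phi$, we find

$$
\begin{aligned}
\int_{R_Q}|\partial_B\Phi|^2|v|^2dm_B
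&\le C\,m_B(R_Q)\,\mathcal A_Q(v)^2\sup_{R_Q}|\partial_B\Phi|^2\\
&\le C\,m_B(R_Q)\sup_{R_Q}|F\partial_B\Phi|^2\\
&\le C\int_{\Delta_Q}|F\partial_B\Phi|^2dm_B .
\end{aligned}
$$

Sum over $Q$, and use bounded overlap and the holomorphic case. ∎

**Lemma 4.** *Let $\Phi\in\mathcal M(\mathcal E)$. Let $\tau$ be a linear or conjugate-linear map from $\mathcal E$ to the bounded operators $\mathcal F\to\mathcal F'$, with $\|\tau(e)\|\le|e|$. Then*

$$
\|\tau(\Phi)u\|_{\mathcal X(\mathcal F')}\le C\|\Phi\|_{\mathcal M}\|u\|_{\mathcal X(\mathcal F)}
$$

*for every mixed space $\mathcal X$ with no factor $H_i$. If $\tau$ is linear, this holds for every mixed space.*

*Proof.* Let $D$ be one of the operators that define the norm of $\mathcal X$. By the product rule, $D(\tau(\Phi)u)$ is a sum of terms $D'\tau(\Phi)\,D''u$, where $D=D'D''$ and the types of $D'$ and $D''$ are disjoint. If $D'$ has type $B$, then $\|D'\tau(\Phi)\|\le|\partial_B\Phi|$. Apply (C.1) to $D''u(\cdot,y)$ and integrate in $y$. This proves the bound.

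If $\tau$ is linear, then $\tau(\Phi)$ is holomorphic, so multiplication by it preserves each condition $\bar\partial_iu=0$. ∎

### C.2. Division in the Hilbert space

**Lemma 5.** *There is a bounded operator $\mathcal C_i:L_i\to W_i$ with $\bar\partial\,\mathcal C_i=\mathrm{id}$.*

*Proof.* Take the Cauchy transform

$$
\mathcal C_ig(z)=\frac1\pi\int_{\mathbb D}\frac{g(\zeta)}{z-\zeta}\,dV(\zeta).
$$

For $g\in C_c^\infty(\mathbb D)$, we have $\bar\partial\,\mathcal C_ig=g$, and $\partial\,\mathcal C_ig$ is the Beurling transform of $g$. On $\mathbb D$, the function $|\mathcal C_ig|$ is at most a constant times the Hardy–Littlewood maximal function of $g$.

Since $0\le a_i<1$, the function $\big|1-|z|\big|^{a_i}$ is an $A_2$ weight on $\mathbb C$. The maximal operator and the Beurling transform are bounded on $L^2$ of any $A_2$ weight [CF]. The lemma follows by density. ∎

Let $f$ be as in Theorem 3, and let $\Lambda=\bigoplus_{p\ge0}\Lambda^p\ell^2$ be the exterior Hilbert space over $\ell^2$. For $e\in\ell^2$, let $\iota(e)$ be the adjoint of $x\mapsto\bar e\wedge x$. The map $\iota$ is linear, and

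$$
\iota(e)^2=0,\qquad\iota(e)\iota(e)^*+\iota(e)^*\iota(e)=|e|^2 .
$$

The operator $\iota(e)$ lowers the degree by one, vanishes on $\Lambda^0=\mathbb C$, and sends $x\in\Lambda^1=\ell^2$ to $\sum_je_jx_j$.

Let $d$ and $d^\dagger$ denote pointwise multiplication by $\iota(f(z))$ and $\iota(f(z))^*$. By Lemma 4, $d$ is bounded on $\mathcal X(\Lambda)$ for every mixed space. It commutes with each $\bar\partial_i$.

**Proposition 3.** *Let $\mathcal X$ be a mixed space with exactly $p$ factors of the form $H_i$. If $x\in\mathcal X(\Lambda)$ and $dx=0$, then $x=dy$ for some $y\in\mathcal X(\Lambda)$ with*

$$
\|y\|\le M_p\|x\|,\qquad M_p=C\delta^{-(n+1)2^{p+1}} .
$$

*Proof.* We use induction on $p$.

*Initialization: $p=0$.* Put $\rho=|f|^2$, so that $\delta^2\le\rho\le1$. By Lemma 4, $d^\dagger$ is bounded on $\mathcal X(\Lambda)$. Hence so is multiplication by $\rho=dd^\dagger+d^\dagger d$.

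For any operator $D$ occurring in the norm of $\mathcal X$, we have almost everywhere

$$
D(u/\rho)=\sum_{j=0}^n(-1)^j\binom{n+1}{j+1}\rho^{-j-1}D(\rho^ju). \tag{C.2}
$$

To see this, fix $z_0$ and let $\rho_0=\rho(z_0)$. Then

$$
\frac1\rho-\sum_{j=0}^n(-1)^j\binom{n+1}{j+1}\rho_0^{-j-1}\rho^j=\frac{(1-\rho/\rho_0)^{n+1}}{\rho}.
$$

All derivatives of order at most $n$ of the right-hand side vanish at $z_0$. Since $D$ has order at most $n$, the product rule gives (C.2).

It follows that $\|u/\rho\|\le C\delta^{-2n-2}\|u\|$ on $\mathcal X(\Lambda)$. Put $y=d^\dagger x/\rho$. This has the required norm, and $dy=(\rho x-d^\dagger dx)/\rho=x$.

*Induction: $p\ge1$.* Write $\mathcal X=H_i\otimes\mathcal Y$. Both $W_i\otimes\mathcal Y$ and $L_i\otimes\mathcal Y$ have $p-1$ holomorphic factors.

The induction hypothesis gives $y_0\in(W_i\otimes\mathcal Y)(\Lambda)$ with $dy_0=x$. Then $\bar\partial_iy_0\in(L_i\otimes\mathcal Y)(\Lambda)$ and $d\bar\partial_iy_0=\bar\partial_ix=0$. A second use of the hypothesis gives $t\in(L_i\otimes\mathcal Y)(\Lambda)$ with $dt=\bar\partial_iy_0$. Set

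$$
y=y_0-d\,\mathcal C_it ,
$$

where $\mathcal C_i$ acts in the $i$th variable. Then $dy=x$ and $\bar\partial_iy=\bar\partial_iy_0-dt=0$. So $y\in\mathcal X(\Lambda)$, and $\|y\|\le(M_{p-1}+CM_{p-1}^2)\|x\|$. ∎

### C.3. End of the proof

Let $u\in H$, regarded as a $\Lambda^0$-valued function. Then $du=0$. Proposition 3 with $p=n$ gives $y\in H(\Lambda)$ with $dy=u$. The component of $y$ of degree one is a function $(y_j)\in H(\ell^2)$ with $\sum_jf_jy_j=u$ and norm at most $M_n\|u\|$.

Apply Theorem 2 with $Z=\mathbb D^n$, $\Theta_zx=\sum_jf_j(z)x_j$ and $b_z=1$. ∎

## Appendix D. Proofs of Theorem 4 and Corollary 2

Lemma 4, with $\tau(e)x=\sum_je_jx_j$, shows that a column multiplier $\Phi=(\varphi_j)$ is also bounded as a row:

$$
\Big\|\sum_j\varphi_ju_j\Big\|\le C\|\Phi\|_{\mathcal M}\Big(\sum_j\|u_j\|^2\Big)^{1/2}. \tag{D.1}
$$

Taking $u_j=\theta_j\varphi_ju$, where the $\theta_j$ are multipliers, we get

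$$
\Big\|\sum_j\theta_j\varphi_j^2\Big\|_{\mathcal M}\le C\|\Phi\|_{\mathcal M}^2\,\sup_j\|\theta_j\|_{\mathcal M}. \tag{D.2}
$$

### D.1. Proof of Theorem 4

The implications i) ⇒ ii) ⇒ iii) hold in every reproducing kernel Hilbert space whose kernel functions are nonzero [AM, Ch. 9]. Assume iii), and write $\hat k_j=k_{z_j}/\|k_{z_j}\|$.

*Step 1: columns from biorthogonal systems.* Let $J$ be a set of indices. Suppose that there are $e_j\in H$ with

$$
\|e_j\|\le M,\qquad\langle e_j,\hat k_l\rangle=\delta_{jl}\qquad(j,l\in J). \tag{D.3}
$$

For $u\in H$, put $g=(\langle u,\hat k_j\rangle e_j)_{j\in J}$. If $M_C^2$ is the supremum in (C), then $\|g\|\le MM_C\|u\|$. For $l\in J$, the value $g(z_l)$ is $u(z_l)$ times the $l$th unit vector of $\ell^2(J)$. Theorem 2 therefore gives a column multiplier $(\varphi_j)_{j\in J}$ of norm at most $CMM_C$, with $\varphi_j(z_l)=\delta_{jl}$ for $j,l\in J$.

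By (D.2), the map $(\lambda_j)\mapsto\sum_j\lambda_j\varphi_j^2$ is a bounded linear interpolation operator for $(z_j)_{j\in J}$. So it suffices to prove (D.3) for the set of all indices.

*Step 2: pairs of points.* By (S), condition (D.3) holds for every two-element set $J$, with a uniform constant. Step 1 gives multipliers $\theta_{jl}$, for $j\ne l$, such that

$$
\theta_{jl}(z_j)=1,\qquad\theta_{jl}(z_l)=0,\qquad\sup_{j\ne l}\|\theta_{jl}\|_{\mathcal M}<\infty .
$$

*Step 3: the whole sequence.* We use the Feichtinger theorem: every Bessel sequence of unit vectors in a Hilbert space is a finite union of Riesz sequences [MSS, CCLV]. Condition (C) says that $(\hat k_j)$ is a Bessel sequence. So the indices can be partitioned into sets $J_1,\dots,J_r$, each of which satisfies (D.3).

Let $(\varphi_j)_{j\in J_s}$ be the column that Step 1 gives for $J_s$. For any index $l$, define

$$
\psi_{s,l}=1-\sum_{j\in J_s,\ j\ne l}\theta_{jl}\varphi_j^2,\qquad e_l=\hat k_l\prod_{s=1}^r\psi_{s,l}.
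$$

By (D.2), the multipliers $\psi_{s,l}$ are bounded in norm uniformly in $l$. Hence $\sup_l\|e_l\|<\infty$. Moreover, $\psi_{s,l}(z_l)=1$, and $\psi_{s,l}(z_j)=0$ for $j\in J_s\setminus\{l\}$. Thus $\langle e_l,\hat k_j\rangle=\delta_{jl}$ for all $j$ and $l$, which is (D.3). ∎

### D.2. Proof of Corollary 2

*Item i).* Normalize $h$, take $U$ from Theorem 1, and write $h=(h/U)/(1/U)$.

*Item ii).* If $h$ lies in an invariant subspace, then so does the multiplier $\varphi=h/U$, because $1/U\in\mathcal M$. If polynomials $p_j$ converge to $U$ in $H$, then $p_j\varphi\to h$. So $h$ lies in the invariant subspace generated by $\varphi$.

*Item iii).* After discarding zero terms and rescaling, we may assume that $\|u_j\|=\|v_j\|$ for all $j$. Theorem 1 gives $u_j=U\varphi_j$, where $\|U\|\le C$ and $(\varphi_j)$ is a column multiplier of norm at most $C$. Take $u=U$ and $v=\sum_j\varphi_jv_j$, and use (D.1). ∎

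## Appendix E. Table of notations

| Notation | Meaning |
|---|---|
| $H$, $\mathcal M$, $\mathcal M(\mathcal E)$ | Dirichlet-type space, multipliers, column multipliers |
| $k$, $\kappa$ | Kernel of $H$, equivalent kernel with values in a sector |
| $T$, $R_Q$, $\Delta_Q$ | Dyadic tree, cell, enlarged cell |
| $w_i$, $K_i$ | Weight and kernel on the tree |
| $G$, $\Gamma$ | Random grid and its set of cells |
| $\xi$, $\mathbb E_z$ | Normalized indicator of $G$, expectation given $z\in G$ |
| $N(u)$, $u^*$ | Grid norm, maximal function on the grid |
| $W_i$, $L_i$, $\mathcal X$ | Sobolev space, Lebesgue space, mixed space |
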